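\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\WW}{\mathbb W}
\newcommand{\Stab}{\mathbb S_{2}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Diff}{Diff}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Periodic orientation reversal]{Periodic orientation reversal of exotic spheres and the divided \(\beta\)-family}
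\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, for every \(N\), an exotic sphere which has an orientation-reversing diffeomorphism but has none of order at most \(N\). The failure is invisible to the mapping class group, where every orientation-reversing element has order two or four.

The obstruction has chromatic height two. An exotic sphere of order two and dimension \(n\equiv 6\bmod 8\) determines the polar part of a Laurent series on the mod \(2\) Lubin--Tate disc. A reversal of fixed order forces the pole to have order \(O(\log n)\), while the divided \(\beta\)-family contains spheres whose poles grow like a power of \(n\).
\end{abstract}

\maketitle

\section{Introduction}

In classifying the smooth structures on spheres \cite{KM}, Kervaire and Milnor assembled the oriented homotopy \(n\)-spheres into a group \(\Theta_{n}\), with inverses given by changing the orientation. For \(n\geq 5\), a homotopy sphere therefore has an orientation-reversing diffeomorphism exactly when it has order at most two in \(\Theta_{n}\). This diffeomorphism comes from the \(h\)-cobordism theorem, which says nothing about its order. In familiar examples one can find an involution: a reflection of the standard sphere, or complex conjugation on a Brieskorn model of the Kervaire sphere.

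The problem of finding the least order of an orientation-reversing map was studied by M\"ullner, who showed that every power of \(2\) occurs for some lens space \cite{Mullner}. His obstruction depends only on the homotopy type, so it cannot apply to spheres. In the orientation-preserving case, Abresch--Dur\'an--P\"uttmann--Rigas have asked which isotopy classes of diffeomorphisms of a sphere contain maps of finite order \cite{ADPR}.

For orientation reversal of a homotopy sphere, the evident obstructions vanish. There is always a topological reflection, and the fourth power of any orientation-reversing diffeomorphism is isotopic to the identity (Proposition~\ref{prop:MCG}). This raises the question of whether a homotopy sphere that can be reversed at all can be reversed by a diffeomorphism of order two or four, or at least of universally bounded order. The answer is no.

\begin{theorem}\label{thm:Main}
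There is a sequence of homotopy spheres \(\Sigma_{1},\Sigma_{2},\dots\), all of which have orientation-reversing diffeomorphisms, such that for every \(N\), only finitely many of them have one of order at most \(N\).
\end{theorem}

This is a strong failure of Nielsen realization, since it persists when the group is allowed to grow by any amount fixed in advance.

\begin{corollary}\label{cor:Nielsen}
For every \(N\), there are a homotopy sphere \(\Sigma\) and a cyclic subgroup of \(\pi_{0}\Diff(\Sigma)\) of order two or four which is not the image of any subgroup of \(\Diff(\Sigma)\) of order at most \(N\).
\end{corollary}

We do not determine whether the \(\Sigma_{i}\) can be reversed by diffeomorphisms of some larger finite order; see Section~\ref{sec:Towards}.

The passage from actions on exotic spheres to stable homotopy goes back to Schultz, who showed that an action of odd prime order forces the Pontryagin--Thom invariant to extend over a stunted lens space \cite{Schultz}. Recent work of Kuhn--Quigley--Wang sharpens this and gives a converse in a range \cite{KQW}, and for involutions, Stolz related the existence of actions to Mahowald's root invariant \cite{Stolz}. In Section~\ref{sec:Thom}, we prove the form of Schultz's obstruction that we need, for orientation-reversing actions of cyclic \(2\)-groups which need not have fixed points.

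To use it, we must rule out all possible linear models for the action at once. For a homotopy sphere \(\Sigma\) of order two and dimension \(n\equiv 6\bmod 8\), we define in Section~\ref{sec:Poles} a natural number \(\pol(\Sigma)\). It measures the power of \(v_{1}\) in the denominator of the corresponding element of the divided \(\beta\)-family of Miller--Ravenel--Wilson \cite{MRW}. The Thom spectrum of a non-orientable representation has its Lubin--Tate cohomology in the parity opposite to that of its bottom cell, and in Section~\ref{sec:Bounds} we use this to bound the denominator.

\begin{theorem}\label{thm:Obstruction}
For each \(k\geq 1\), there is a constant \(c_{k}\) with the following property. If a homotopy sphere \(\Sigma\) of dimension \(n\equiv 6\bmod 8\) has an orientation-reversing diffeomorphism of order \(2^{k}\), then
\[
\pol(\Sigma)\leq c_{k}\log_{2}n.
\]
If the diffeomorphism has a fixed point, then
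\[
\pol(\Sigma)\leq 2^{k-1}(k+\log_{2}n).
\]
\end{theorem}

The periodicity theorem gives arbitrarily large denominators, but with no control on the dimension. In Section~\ref{sec:Examples}, we make the relevant part of the argument of Hopkins--Smith \cite{HS} quantitative.

\begin{theorem}\label{thm:Examples}
There are a constant \(d\) and, for each \(i\geq 1\), a homotopy sphere \(\Sigma_{i}\) of order two and dimension \(n_{i}\equiv 6\bmod 8\) such that
\[
n_{i}<32^{i}d\quad\text{and}\quad\pol(\Sigma_{i})=2^{i+2}.
\]
\end{theorem}

Theorem~\ref{thm:Main} follows by comparing the two rates of growth.

\section{Linear models and Thom spectra}\label{sec:Thom}

\begin{notation}
Let \(G=C_{2^{k}}\), with \(k\geq 1\). Let \(\sigma\) be the real sign representation of \(G\), and let \(\lambda\) be a faithful complex character. Throughout, \(n\) is a positive integer congruent to \(6\) modulo \(8\).
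\end{notation}

Since \(\pi_{n}SO=0\), an oriented homotopy \(n\)-sphere \(\Sigma\) has a unique stable framing. We write \(\alpha(\Sigma)\) for the \(2\)-primary part of the resulting element of the stable \(n\)-stem. We call a smooth action of \(G\) on \(\Sigma\) \emph{reversing} if a generator reverses the orientation.

\begin{lemma}\label{lem:Model}
For any reversing action of \(G\) on a homotopy \(n\)-sphere \(\Sigma\), there are a complex representation \(W\) of real dimension \(n\) and a \(G\)-map of odd degree
\[
\phi\colon\Sigma\to S(\sigma\oplus W).
\]
If \(\Sigma^{G}\neq\emptyset\), then we can take \(W^{G}\neq 0\).
\end{lemma}
\begin{proof}
It suffices to find a map of odd degree to \(S(V)\) for some real representation \(V\) of dimension \(n+1\). Indeed, \(V\) is then non-orientable and of odd dimension. It therefore contains \(\sigma\) an odd number of times and the trivial representation an even number of times, so \(V=\sigma\oplus W\) with \(W\) complex.

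If there is a fixed point \(p\), we take \(V=T_{p}\Sigma\oplus\R\) and collapse the complement of an invariant disc about \(p\).

Otherwise, let \(H\neq G\) be the largest subgroup with a fixed point \(p\). By Smith theory \cite[Chapter III]{Bredon}, each \(\Sigma^{K}\) with \(K\subset H\) is a mod \(2\) homology sphere. Since \(H\) preserves the orientation, the normal representation to \(\Sigma^{H}\) at \(p\) admits a complex structure, and so it is the restriction of a complex representation \(W_{0}\) of \(G\). In particular, \(m=\dim\Sigma^{H}\) is even. The group \(G/H\) acts freely on \(\Sigma^{H}\), which has Euler characteristic \(2\), so \(H\) has index \(2\). Let
\[
V=(m+1)\sigma\oplus W_{0}.
\]
Then \(\dim\Sigma^{K}=\dim S(V)^{K}\) for all \(K\subset H\), and there is no obstruction to building a \(G\)-map \(\phi\colon\Sigma\to S(V)\) one cell at a time.

By the Borsuk--Ulam theorem, \(\phi^{H}\) is a mod \(2\) homology isomorphism. Suppose that \(\phi^{K}\) is one, and let \(K'\subset K\) have index \(2\). The reduced \(K/K'\)-Borel cohomologies of \(\Sigma^{K'}\) and \(S(V)^{K'}\) are free of rank one over \(H^{\ast}(BC_{2};\F_{2})\), on generators of the same degree. By the localization theorem, the map between them is non-zero, so it is an isomorphism. Thus \(\phi^{K'}\) is a mod \(2\) homology isomorphism, and by induction so is \(\phi\).
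\end{proof}

\begin{definition}
For a complex representation \(W\) of real dimension \(n\), let
\[
X_{W}=S^{-1}\wedge BG^{\sigma\oplus W}.
\]
This Thom spectrum has its bottom cell in dimension \(n\).
\end{definition}

We say that a map to the sphere spectrum is \emph{\(K(1)\)-null} if its composite with the map to the \(K(1)\)-local sphere at the prime \(2\) is null. Such maps come from the cokernel of \(J\) space. As usual, \(SF\) denotes the space of stable self-maps of the sphere of degree one.

\begin{theorem}[{Sullivan, Hodgkin--Snaith; see \cite[Chapter 5]{MM}, \cite{HodgkinSnaith}}]\label{thm:CokJ}
After localizing at \(2\), there are a space \(C\) and a map \(C\to SF\) such that
\begin{enumerate}
\item the composite \(C\to SF\to F/O\) has a left homotopy inverse,
\item the map \(\pi_{n}C\to\pi_{n}SF\) is an isomorphism for \(n\equiv 6\bmod 8\), and
\item the reduced mod \(2\) \(K\)-theory of \(C\) vanishes.
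\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:Extension}
In the situation of Lemma~\ref{lem:Model}, there is a \(K(1)\)-null map
\[
\tilde\alpha\colon X_{W}\to S^{0}_{(2)}
\]
whose restriction to the bottom cell is \(\alpha(\Sigma)\).
\end{proposition}
\begin{proof}
We work \(2\)-locally, and we write \(V=\sigma\oplus W\) and \(\alpha=\alpha(\Sigma)\). By Atiyah duality, the fiberwise Spivak fibration of \(\Sigma_{hG}\to BG\) is \(S^{-T\Sigma}\), and similarly for \(S(V)\). The Spivak fibration and its fundamental class are characterized by Poincar\'e duality (see \cite{Klein}), so they are preserved by the fiberwise \(2\)-local equivalence \(\phi\). We obtain a trivialization of the \(2\)-local spherical fibration of
\[
T\Sigma-\phi^{\ast}TS(V)
\]
over \(\Sigma_{hG}\). After rescaling by a unit of \(\Z_{(2)}\), this is classified by a map \(\Sigma_{hG}\to F/O\), the normal invariant of \(\phi\).

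Over the fiber \(\Sigma\), both stable tangent bundles are framed. The trivialization is then a unit \(a+b\in\pi^{0}(\Sigma_{+})=\Z_{(2)}\oplus\pi_{n}S^{0}_{(2)}\), and it satisfies
\[
\phi_{\ast}\big((a+b)\cap[\Sigma]\big)=[S(V)]
\]
in framed bordism. Projecting to a point gives \(a\alpha+b=0\). Up to sign, the normal invariant therefore restricts on \(\Sigma\) to the image of \(\alpha\) in \(\pi_{n}(F/O)\).

By Theorem~\ref{thm:CokJ}, the composite
\[
\Sigma_{hG}\to F/O\to C\to SF\simeq Q_{0}S^{0}
\]
restricts to \(\pm\alpha\) on \(\Sigma\). Its adjoint is a stable map \((\Sigma_{hG})_{+}\to S^{0}\) which factors through the suspension spectrum of \(C\), and so it is \(K(1)\)-null. The cofiber sequence \(S(V)_{+}\to S^{0}\to S^{V}\) gives a stable map
\[
X_{W}\to\big(S(V)_{hG}\big)_{+}\simeq(\Sigma_{hG})_{+}.
\]
Composing the two and multiplying by a unit of \(\Z_{(2)}\) gives \(\tilde\alpha\).
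\end{proof}

From now on, \(S\) denotes the \(2\)-complete sphere spectrum.

\begin{lemma}\label{lem:Finite}
The group \([X_{W},S]\) is finite.
\end{lemma}
\begin{proof}
Let \(V=\sigma\oplus W\). By the Segal conjecture \cite{Carlsson}, this group is the \(2\)-completion of the finitely generated equivariant stem \(\pi^{G}_{V-1}S^{0}\). Rationally, that stem is
\[
\prod_{K\subset G}\tilde H^{1}\big(S^{V^{K}};\Q\big)^{G/K}.
\]
If \(V^{K}\) has dimension one, then it is \(\sigma\), and a generator of \(G/K\) acts by \(-1\). Every factor therefore vanishes.
\end{proof}

\section{Poles in Lubin--Tate theory}\label{sec:Poles}

\subsection{The pole order of an element of order two}

\begin{notation}
Let \(E\) be the Lubin--Tate spectrum of the height \(2\) Honda formal group over \(\F_{4}\), and let \(E'=L_{K(1)}E\). With \(\WW\) the Witt vectors of \(\F_{4}\) and \(|u|=2\), we have
\[
E_{\ast}=\WW[[u_{1}]][u^{\pm1}]\quad\text{and}\quad E'_{\ast}=\WW((u_{1}))^{\wedge}_{2}[u^{\pm1}].
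\]
The stabilizer group \(\Stab\) acts on these spectra \cite{GH}. The action on homotopy is \(\WW\)-linear, and it fixes \(v_{1}=u_{1}u\) modulo \(2\).
\end{notation}

We recall a well-known fact about this action.

\begin{lemma}\label{lem:Faithful}
The infinite group \(\Stab/\Z_{2}^{\times}\) acts faithfully on \(\F_{4}((u_{1}))\), and the fixed field is \(\F_{4}\).
\end{lemma}
\begin{proof}
An element acting trivially lifts to an automorphism of the universal deformation over \(\F_{4}[[u_{1}]]\). This formal group generically has height one, so its automorphisms are just \(\Z_{2}^{\times}\). If there were a non-constant invariant, there would be an invariant \(t\neq 0\) of positive valuation. The group would then act faithfully on a finite extension of \(\F_{4}((t))\) while fixing that field, which is impossible.
\end{proof}

Let \(Q\) be the cofiber of \(S\to L_{K(1)}S\), and let \(E'/E\) be the cofiber of \(E\to E'\). A \(K(1)\)-null map \(\beta\colon X\to S\) lifts to \(S^{-1}\wedge Q\). Composing a lift with the unit \(Q\to E'/E\) gives an \(\Stab\)-invariant class
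\[
\theta(\beta)\in(E'/E)^{-1}(X).
\]
Changing the lift changes \(\theta(\beta)\) by the image of an \(\Stab\)-invariant element of \((E')^{-1}(X)\).

We apply this to the Moore spectrum \(M=S^{n}\cup_{2}e^{n+1}\), for which
\[
(E'/E)^{-1}(M)=\big(\F_{4}((u_{1}))/\F_{4}[[u_{1}]]\big)\cdot u^{(n+2)/2}.
\]
By Lemma~\ref{lem:Faithful}, the invariants in \((E')^{-1}(M)\) are the constant multiples of \(v_{1}^{(n+2)/2}\). These have no pole, so here \(\theta\) has no indeterminacy.

\begin{lemma}
Any \(\alpha\in\pi_{n}S\) with \(2\alpha=0\) extends to a \(K(1)\)-null map \(\bar\alpha\colon M\to S\), and \(\theta(\bar\alpha)\) depends only on \(\alpha\).
\end{lemma}
\begin{proof}
For \(n\equiv 6\bmod 8\), the group \(\pi_{n}L_{K(1)}S\) is zero, the map \(\pi_{n+1}S\to\pi_{n+1}L_{K(1)}S\) is onto, and \(\pi_{n+2}L_{K(1)}S\) is finite \cite{Adams, Bousfield}. The first two facts allow us to make any extension \(K(1)\)-null by changing it on the top cell.

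Two \(K(1)\)-null extensions differ by some \(\gamma\in\pi_{n+1}S\) whose image in \(\pi_{n+1}L_{K(1)}S\) is divisible by \(2\). After changing \(\gamma\) by a multiple of \(2\), we may assume that \(\gamma\) is itself \(K(1)\)-null. The two values of \(\theta\) then differ by the reduction of \(\theta(\gamma)\in E'_{n+2}/E_{n+2}\). This group is torsion-free and \(\pi_{n+2}Q\) is finite, so \(\theta(\gamma)=0\).
\end{proof}

\begin{definition}
The \emph{pole order} \(\pol(\alpha)\) is the least \(j\geq 0\) such that \(u_{1}^{j}\theta(\bar\alpha)=0\). If \(\Sigma\in\Theta_{n}\) satisfies \(2\Sigma=0\), then let \(\pol(\Sigma)=\pol(\alpha(\Sigma))\).
\end{definition}

\subsection{The cohomology of \texorpdfstring{\(X_{W}\)}{XW}}

Let \(x\in E^{0}(BG)\) be the Euler class of \(\lambda\), so that \([i](x)\) is the Euler class of \(\lambda^{i}\).

\begin{definition}
Let \(\Phi(x)=[2^{k}](x)/[2^{k-1}](x)\), and let
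\[
A=E_{0}[[x]]/\Phi(x)\quad\text{and}\quad B=E'_{0}[[x]]/\Phi(x).
\]
\end{definition}

These are quotients of \(E^{0}(BG)\) and \((E')^{0}(BG)\) by invariant ideals, so \(\Stab\) acts on them. It multiplies each Euler class by a unit.

\begin{lemma}\label{lem:Rings}\mbox{}
\begin{enumerate}
\item The ring \(A\) is a local domain, finite over \(E_{0}\), and \(A/x=\F_{4}[[u_{1}]]\).
\item The ring \(B\) is a complete discrete valuation ring with uniformizer \(x\) and residue field \(\F_{4}((u_{1}))\). It is totally ramified of degree \(2^{k-1}\) over \(E'_{0}\).
\item The map \(A\to B\) is injective, and \(A\cap xB=xA\).
\item For \(0<i<2^{k}\), the element \([i](x)\) divides \(2\) in \(A\).
\item We have \(2=x^{2^{k-1}}\epsilon\) in \(A\), where \(\epsilon\) reduces to a unit multiple of \(u_{1}^{2^{k-1}}\) in \(A/x\).
\end{enumerate}
\end{lemma}
\begin{proof}
We have \(\Phi(0)=2\), so \(A\) is a regular local ring with \(A/x=E_{0}/2\). It is finite and free over \(E_{0}\) by Weierstrass preparation. Modulo \(2\), the lowest term of \(\Phi\) is a unit multiple of \((u_{1}x)^{2^{k-1}}\). This gives (5). It also shows that over \(E'_{0}\), the series \(\Phi\) is a unit times an Eisenstein polynomial of degree \(2^{k-1}\), which gives (2).

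The kernel of \(A\to B\) is a prime which meets \(E_{0}\) trivially, so it is zero. The rest of (3) holds because \(A/x\to B/x\) is injective. Finally, \([i](x)\) divides \([2^{k-1}](x)\) in \(A\), and \(\Phi(x)\equiv 2\) modulo \([2^{k-1}](x)\).
\end{proof}

\begin{notation}\label{not:U}
Write \(W=\C^{\mu}\oplus\lambda^{i_{1}}\oplus\dots\oplus\lambda^{i_{s}}\), where \(\C^{\mu}=W^{G}\) and \(0<i_{r}<2^{k}\). Let
\[
U=[2^{k-1}](x)\cdot[i_{1}](x)\cdots[i_{s}](x)\in A.
\]
This is non-zero by Lemma~\ref{lem:Rings}(4).
\end{notation}

A generator of \(G\) gives a map \(S^{1}=B\Z\to BG\). Over this circle, \(W\) is trivial and \(\sigma\) is the M\"obius bundle, so on Thom spectra we get a map \(M\to X_{W}\) extending the bottom cell. As in Hill--Zeng \cite[Section 3]{HZ}, passing from \(G\) to \(\Z\) amounts to killing the Euler class of \(\lambda\). We need the following form of this.

\begin{proposition}\label{prop:Cohomology}
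We have \(E^{0}(X_{W})=0\), and there are compatible \(\Stab\)-equivariant isomorphisms
\[
E^{-1}(X_{W})\cong A\cdot Uu^{\mu}\quad\text{and}\quad(E')^{-1}(X_{W})\cong B\cdot Uu^{\mu}.
\]
Up to a unit of \(E_{\ast}/2\), restriction to \(M\) sends \(h\cdot Uu^{\mu}\) to the reduction of \(h\) modulo \(x\).
\end{proposition}
\begin{proof}
Let \(R\) be \(E\) or \(E'\), and let \(H\subset G\) have index \(2\). In the cofiber sequence
\[
BH^{W}\to BG^{W}\to BG^{\sigma\oplus W},
\]
the first two terms have even \(R\)-cohomology. Under the Thom isomorphism, the first map induces the surjection
\[
R_{0}[[x]]/[2^{k}](x)\to R_{0}[[x]]/[2^{k-1}](x).
\]
Hence \(R^{0}(X_{W})=0\), and \(R^{-1}(X_{W})\) is free of rank one over \(R_{0}[[x]]/\Phi(x)\), generated by \([2^{k-1}](x)\) times the Thom class. Restriction along the inclusion \(S^{2\mu}\wedge BG_{+}\to BG^{\sigma\oplus W}\) gives an equivariant map to \(Bu^{\mu}\) which takes this generator to \(Uu^{\mu}\). The map is injective by Lemma~\ref{lem:Rings}.

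The class \(x\) vanishes on the circle, so for the last claim we only need the generator to restrict to a generator. By the Thom isomorphism, we may omit \(W\). The generator is then pulled back from the Euler class of the complexified tautological line on \(BC_{2}^{\sigma}\simeq\R P^{\infty}\), and this restricts to a generator on \(\R P^{2}\).
\end{proof}

\begin{corollary}\label{cor:h}
Suppose that \(\Sigma\) has a reversing action of \(G\), that \(W\) is as in Lemma~\ref{lem:Model}, and that \(j=\pol(\Sigma)>0\). Then there is an \(h\in B\) such that
\begin{enumerate}
\item the reduction of \(h\) in \(\F_{4}((u_{1}))\) has a pole of order exactly \(j\),
\item for all \(g\in\Stab\), we have \((g-1)(hUu^{\mu})\in A\cdot Uu^{\mu}\), and
\item the class \(hUu^{\mu}\) is the sum of an element of \(A[1/2]u^{\mu}\) and an \(\Stab\)-invariant element of \(B[1/2]u^{\mu}\).
\end{enumerate}
\end{corollary}
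\begin{proof}
Let \(\tilde\alpha\) be given by Proposition~\ref{prop:Extension}. By Proposition~\ref{prop:Cohomology}, the class \(\theta(\tilde\alpha)\) lies in \(B\cdot Uu^{\mu}/A\cdot Uu^{\mu}\), and we take \(hUu^{\mu}\) to be a representative. Restricting to \(M\) gives (1), and the invariance of \(\theta(\tilde\alpha)\) is (2). By Lemma~\ref{lem:Finite}, \(2^{r}\tilde\alpha=0\) for some \(r\). Thus \(2^{r}\theta(\tilde\alpha)\) is the image of an invariant element of \((E')^{-1}(X_{W})\), which gives (3).
\end{proof}

\section{Bounding the pole order}\label{sec:Bounds}

In this section, \(h\) and \(j\) are as in Corollary~\ref{cor:h}. The argument depends on whether \(\mu\) vanishes.

\subsection{Actions with a fixed point}

When \(\mu>0\), we only need the center of \(\Stab\).

\begin{proposition}\label{prop:Fixed}
If \(\mu>0\), then \(j\leq 2^{k-1}(k+\log_{2}n)\).
\end{proposition}
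\begin{proof}
Let \(\ell=1+2^{k+1}\). There is a central element of \(\Stab\) which fixes \(E'_{0}\), multiplies \(u\) by \(\ell\), and sends \(x\) to \([\ell](x)=x\). It acts trivially on \(B\), so Corollary~\ref{cor:h}(2) says that \((\ell^{\mu}-1)h\in A\). Since \(\mu\leq n/2\), the \(2\)-adic valuation \(t\) of \(\ell^{\mu}-1\) is at most \(k+\log_{2}n\).

By parts (3) and (5) of Lemma~\ref{lem:Rings}, the relation \(2^{t}h\in A\) implies that \(\epsilon^{t}h\in A\). Reducing modulo \(x\) gives \(j\leq 2^{k-1}t\).
\end{proof}

\subsection{Laurent expansions}

When \(\mu=0\), the center gives no information. We will instead differentiate the action of a non-central element, and for this we expand the elements of \(B\) as Laurent series.

Let \(\cO\) be the ring of integers in a finite extension of \(\Q_{2}\), with \(|2|=1/2\). For a Laurent series \(f=\sum_{i\in\Z}a_{i}z^{i}\) over \(\cO[1/2]\) and for \(0<\rho\leq 1\), let
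\[
|f|_{\rho}=\sup_{i}|a_{i}|\rho^{i}.
\]
For \(\rho<1\), let \(\mathcal A_{\rho}\) be the Banach algebra of series for which \(|a_{i}|\rho^{i}\to 0\) as \(|i|\to\infty\). Its norm is multiplicative. Let \(\cO((z))^{\wedge}\) be the \(2\)-completion of \(\cO((z))\), and let \(\cO((z))^{\dagger}\) be the subring of those of its elements which lie in \(\mathcal A_{\rho}\) for some \(\rho<1\).

\begin{theorem}[{\cite[Section 3]{Matsuda}}]\label{thm:Matsuda}
The ring \(\cO((z))^{\dagger}\) is a henselian discrete valuation ring with completion \(\cO((z))^{\wedge}\). Every finite unramified extension of it has the form \(\cO_{1}((z_{1}))^{\dagger}\), where \(\cO_{1}\) is unramified over \(\cO\) and the inclusion is given by substituting a series in \(z_{1}\) for \(z\).
\end{theorem}

\begin{lemma}
For some \(\cO\), there is a finite extension \(B\subset\cO((z))^{\wedge}\) of discrete valuation rings which carries \(A\) into \(\cO((z))^{\dagger}\), and which is given on \(E_{0}\) by substituting a series for \(u_{1}\).
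\end{lemma}
\begin{proof}
The formal group over \(E'_{0}\) has height one, so its \(2^{k}\)-torsion becomes isomorphic to the group scheme of \(2^{k}\)th roots of unity over a finite unramified extension. If \(\zeta\) is a primitive \(2^{k}\)th root of unity, then \(B\) therefore embeds over \(E'_{0}\) in a finite unramified extension of \(\WW[\zeta]((u_{1}))^{\wedge}\). By Theorem~\ref{thm:Matsuda}, this extension is the completion of an extension \(\cO((z))^{\dagger}\) of \(\WW[\zeta]((u_{1}))^{\dagger}\). The ring \(A\) is integral over \(E_{0}\subset\cO((z))^{\dagger}\), and a henselian discrete valuation ring of characteristic zero is integrally closed in its completion.
\end{proof}

We fix such an embedding. For non-zero \(f\in\cO((z))^{\wedge}\), let \(\nu(f)\) be the least \(i\) with \(|a_{i}|=|f|_{1}\). This is the order in \(z\) of the reduction of \(f\), after dividing by a suitable constant, so it takes products to sums. If \(f\in\cO((z))^{\dagger}\), then
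\begin{equation}\label{eq:Slope}
|f|_{\rho}=|f|_{1}\rho^{\nu(f)}
\end{equation}
for all \(\rho\) sufficiently close to \(1\). Let \(e=\nu(u_{1})\geq 1\).

Now fix a \(\rho<1\) such that \(u_{1}\) and the \([i](x)\), for \(0<i<2^{k}\), lie in \(\mathcal A_{\rho}\) and satisfy \eqref{eq:Slope}, and such that \(|x|_{\rho}<1\). Then \(A\subset\mathcal A_{\rho}\). If \(\fm=(u_{1},x)\) is the maximal ideal of \(A\), there is a \(\delta<1\) such that
\begin{equation}\label{eq:Small}
|a|_{\rho}\leq\delta^{r}\quad\text{for all }r\geq 0\text{ and }a\in\fm^{r}.
\end{equation}
All of these choices depend only on \(k\).

\begin{lemma}\label{lem:Sign}
For \(0<i<2^{k}\), we have \(\nu([i](x))\leq 0\).
\end{lemma}
\begin{proof}
Up to a unit of \(A\), the class \([i](x)\) is one of the classes \(y_{r}=[2^{k-r}](x)\) with \(1\leq r\leq k\). By \eqref{eq:Slope}, it suffices to show that \(|y_{r}|_{\rho}\geq|y_{r}|_{1}\).

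Each \(y_{r}\) divides \(2\) in \(A\), so \(|y_{r}|_{\rho}\geq|2|\). For \(r\geq 2\) we have \(y_{r-1}\in 2y_{r}+y_{r}^{2}A\), and hence \(|y_{r-1}|_{\rho}\leq|y_{r}|_{\rho}^{2}\). By induction,
\[
|y_{r}|_{\rho}\geq|2|^{1/2^{r-1}}.
\]
The right-hand side is \(|y_{r}|_{1}\), by Lemma~\ref{lem:Rings}(2) with \(r\) in place of \(k\).
\end{proof}

\subsection{Actions without fixed points}

The next estimate uses the logarithm of a group element, as in the work of Sen \cite{Sen}. The point is that the constant does not depend on \(W\). We write \(f'\) for \(df/dz\).

\begin{proposition}\label{prop:Derivative}
There is a constant \(c\), depending only on \(k\), with the following property. If \(U\) is as in Notation~\ref{not:U}, and if \(f\in A[1/2]\) satisfies \((g-1)f\in UA\) for all \(g\in\Stab\), then
\[
|f'|_{\rho}\leq c\,|U|_{\rho}.
\]
\end{proposition}
\begin{proof}
Choose \(g\in\Stab\) of infinite order modulo \(\Z_{2}^{\times}\). After replacing \(g\) by a power, we may assume that it acts trivially on the finite groups \(\fm/\fm^{2}\) and \([i](x)A/[i](x)\fm\), for \(0<i<2^{k}\). Then \(g(U)/U\in 1+\fm\) for every \(U\). The operator \(\Delta=g-1\) therefore satisfies
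\[
\Delta(\fm^{r})\subset\fm^{r+1}\quad\text{and}\quad\Delta(U\fm^{r})\subset U\fm^{r+1}
\]
for all \(r\geq 0\). By \eqref{eq:Small}, for \(a\in A[1/2]\) the limit
\[
Da=\lim_{s\to\infty}\frac{g^{2^{s}}a-a}{2^{s}}
=\lim_{s\to\infty}\sum_{r\geq 1}\binom{2^{s}-1}{r-1}\frac{\Delta^{r}a}{r}
=\sum_{r\geq 1}(-1)^{r-1}\frac{\Delta^{r}a}{r}
\]
exists in \(\mathcal A_{\rho}\). The first expression shows that \(D\) is a \(\WW\)-linear derivation, and the last shows that it is \(\fm\)-adically continuous on \(A\). Since \(\Delta^{r}f\in U\fm^{r-1}\), we also have
\begin{equation}\label{eq:Df}
|Df|_{\rho}\leq|U|_{\rho}\cdot\sup_{r\geq 1}r\delta^{r-1}.
\end{equation}

The continuous derivations \(a\mapsto u_{1}'\,Da\) and \(a\mapsto a'\,Du_{1}\) agree on \(u_{1}\), and hence on \(E_{0}\). Since \(A\) is a domain which is algebraic over \(E_{0}\), and \(\mathcal A_{\rho}\) is a domain of characteristic zero, they agree on \(A[1/2]\). Thus
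\[
|f'|_{\rho}\,|Du_{1}|_{\rho}=|u_{1}'|_{\rho}\,|Df|_{\rho},
\]
and by \eqref{eq:Df} it remains to see that \(Du_{1}\neq 0\).

Consider the function \(\Z_{2}\to\mathcal A_{\rho}\) given by
\[
t\mapsto g^{t}u_{1}=\sum_{r\geq 0}\binom{t}{r}\Delta^{r}u_{1}.
\]
Its Mahler coefficients decay geometrically, so by Amice's theorem \cite{Amice} it is analytic on \(2^{s}\Z_{2}\) for some \(s\). Its derivative at a natural number \(t\) is \(D(g^{t}u_{1})\). If \(Du_{1}\) were zero, then \(D\) would vanish on \(E_{0}\), and the function would be constant on \(2^{s}\Z_{2}\). Then \(g^{2^{s}}\) would act trivially on \(E_{0}\), contradicting Lemma~\ref{lem:Faithful}.
\end{proof}

\begin{proposition}\label{prop:Free}
If \(\mu=0\), then \(j\leq c_{k}\log_{2}n\) for a constant \(c_{k}\) depending only on \(k\).
\end{proposition}
\begin{proof}
The \(\Stab\)-invariants of \(B[1/2]\) form a complete discretely valued field, with finite residue field by Lemma~\ref{lem:Faithful}. They are therefore algebraic over \(\Q_{2}\), so their Laurent expansions are constant. By Corollary~\ref{cor:h}, there is thus an \(f\in A[1/2]\) which differs from \(hU\) by a constant, and to which Proposition~\ref{prop:Derivative} applies.

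Let \(\kappa=-\nu(U)\). Since \(U\) is a product of at most \(n/2+1\) of the classes \([i](x)\), Lemma~\ref{lem:Sign} and \eqref{eq:Slope} give
\[
0\leq\kappa\leq c'n\quad\text{and}\quad|U|_{\rho}=|U|_{1}\rho^{-\kappa},
\]
where \(c'\) depends only on \(k\). By Corollary~\ref{cor:h}(1), we have \(|h|_{1}=1\) and \(\nu(h)=-ej\). If \(N=\kappa+ej\), then the coefficient of \(z^{-N}\) in \(hU\) has absolute value \(|U|_{1}\). Because \(N>0\), this is also the coefficient of \(z^{-N}\) in \(f\). The \(2\)-adic absolute value of \(N\) is at least \(1/N\), so
\[
|f'|_{\rho}\geq\frac{1}{N}|U|_{1}\rho^{-N}=\frac{1}{N}|U|_{\rho}\,\rho^{-ej}.
\]
Comparing with Proposition~\ref{prop:Derivative}, we find that
\[
\rho^{-ej}\leq c\,(c'n+ej).
\]
Since \(j\rho^{ej/2}\) is bounded, \(\rho^{-ej/2}\) is at most a constant multiple of \(n\). Taking logarithms gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Obstruction}]
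The diffeomorphism shows that \(2\Sigma=0\), and it generates a reversing action of \(G\). We may assume that \(\pol(\Sigma)>0\). The first bound then follows from Propositions~\ref{prop:Fixed} and~\ref{prop:Free}, after enlarging \(c_{k}\). If there is a fixed point, Lemma~\ref{lem:Model} allows us to take \(\mu>0\), and the second bound is Proposition~\ref{prop:Fixed}.
\end{proof}

\section{Homotopy spheres with large poles}\label{sec:Examples}

\subsection{Central self-maps}

We need \(v_{2}\)-self maps of \(S^{0}/(2,v_{1}^{j})\) whose degree is polynomial in \(j\). At large primes, bounds of this kind were obtained by Oka using ring structures \cite{Oka}. At \(2\), we follow the extension argument of \cite[Section 3]{HS} and keep track of the exponents. All maps in this subsection are graded, and we leave suspensions out of the notation.

\begin{definition}
A self-map \(f\) of a finite spectrum \(Y\) is \emph{central} if it has even degree and \(f\wedge 1=1\wedge f\) on \(Y\wedge Y\).
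\end{definition}

\begin{lemma}\label{lem:Commute}
A central self-map commutes with every self-map of \(Y\).
\end{lemma}
\begin{proof}
Let \(f\) be central, and let \(b=fg-gf\). Since \(1\wedge f\) commutes with \(g\wedge 1\), we have \(b\wedge 1_{Y}=0\). The unit map \(Y\to Y\wedge F(Y,Y)\) is a split monomorphism, and it intertwines \(b\) with \(b\wedge 1=0\). Hence \(b=0\).
\end{proof}

\begin{lemma}\label{lem:Double}
Let \(Y\to Y'\to Y\) be a cofiber sequence of finite spectra, and suppose that \(16\) annihilates the identity of \(Y'\). If \(Y\) has a central \(K(2)\)-equivalence of degree \(d\), then \(Y'\) has one of degree \(32d\).
\end{lemma}
\begin{proof}
Let \(f\) be the given map. By Lemma~\ref{lem:Commute}, it commutes with the connecting map, so it extends to a self-map \(f'\) of \(Y'\). This is a \(K(2)\)-equivalence by the five lemma.

An endomorphism of a cofiber sequence which vanishes on the two outer terms has square zero on the middle term. Applying this to \(Y\wedge Y\to Y'\wedge Y\to Y\wedge Y\) shows that \((f'\wedge 1-1\wedge f)^{2}=0\). Applying it to \(Y'\wedge Y\to Y'\wedge Y'\to Y'\wedge Y\) then shows that
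\[
w=f'\wedge 1-1\wedge f'
\]
satisfies \(w^{4}=0\). Now \(w\) commutes with \(1\wedge f'\), and \(\binom{32}{r}\) is divisible by \(16\) for \(r=1,2,3\). Therefore
\[
(f'\wedge 1)^{32}=(1\wedge f'+w)^{32}=(1\wedge f')^{32},
\]
and \((f')^{32}\) is central.
\end{proof}

Let \(v\) be Adams' self-map of degree \(8\) of the mod \(2\) Moore spectrum \(S/2\) \cite{Adams}. It is a \(K(1)\)-equivalence, and it induces multiplication by \(v_{1}^{4}\) on \(E_{\ast}/2\). Let \(Y_{i}\) be the cofiber of \(v^{2^{i}}\).

\begin{proposition}\label{prop:SelfMaps}
There is a positive multiple \(d\) of \(8\) such that for every \(i\geq 0\), the spectrum \(Y_{i}\) has a central \(K(2)\)-equivalence \(f_{i}\) of degree \(32^{i}d\).
\end{proposition}
\begin{proof}
The spectrum \(Y_{0}\) has type \(2\). By \cite[Theorem 9 and Corollary 3.7]{HS}, it has a \(v_{2}\)-self map \(f\), and the \(v_{2}\)-self maps \(f\wedge 1\) and \(1\wedge f\) agree after raising to a power. We take \(f_{0}\) to be a suitable power of \(f\).

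The identity of \(S/2\) has order \(4\), so the identity of each \(Y_{i}\) is annihilated by \(16\). The octahedral axiom gives cofiber sequences \(Y_{i}\to Y_{i+1}\to Y_{i}\), and we apply Lemma~\ref{lem:Double} inductively.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem~\ref{thm:Examples}]
Fix \(i\geq 1\), and let
\[
j=2^{i+2}\quad\text{and}\quad n=n_{i}=32^{i}d-2j-2.
\]
Then \(n\) is positive and congruent to \(6\) modulo \(8\). Since \(v\) is a \(K(1)\)-equivalence, we have a map of cofiber sequences
\[
\begin{tikzcd}
S/2
	\ar[r, "v^{2^{i}}"]
	\ar[d, equal]
	&
S^{-2j}\wedge S/2
	\ar[r]
	\ar[d, "v^{-2^{i}}"]
	&
S^{-2j}\wedge Y_{i}
	\ar[d]
	\\
S/2
	\ar[r]
	&
L_{K(1)}S\wedge S/2
	\ar[r]
	&
Q\wedge S/2.
\end{tikzcd}
\]
Applying \(f_{i}\) to the bottom cell gives a class \(y\in\pi_{n+2}(S^{-2j}\wedge Y_{i})\). Its boundary is a \(K(1)\)-null element
\[
\bar\alpha\in\pi_{n+1}(S/2)\cong[M,S].
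\]
Let \(\alpha\in\pi_{n}S\) be the restriction of \(\bar\alpha\) to the bottom cell.

By the diagram, \(\theta(\bar\alpha)\) is obtained from the Hurewicz image of \(y\) by applying
\[
E_{\ast}Y_{i}=E_{\ast}/(2,v_{1}^{j})\xrightarrow{v_{1}^{-j}}(E'_{\ast}/2)\big/(E_{\ast}/2).
\]
The cofiber of \(f_{i}\) is finite and \(K(2)\)-acyclic, so \(E_{\ast}f_{i}\) is an isomorphism. The Hurewicz image of \(y\) is therefore a unit, and \(\pol(\alpha)=j\). In particular, \(\alpha\) has order exactly two.

The integer
\[
n+2=2^{i+3}\big(16^{i}d/8-1\big)
\]
is not a power of \(2\), so the Kervaire invariant vanishes in dimension \(n\) \cite{Browder}. Since \(n\) is even and \(\pi_{n}SO=0\), the Pontryagin--Thom construction then identifies \(\Theta_{n}\) with the stable \(n\)-stem \cite{KM}. We take \(\Sigma_{i}\) to be the element of order two corresponding to \(\alpha\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
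Each \(\Sigma_{i}\) has order two, so it has an orientation-reversing diffeomorphism. If it has one of order at most \(N\), then an odd power of this reverses the orientation and has order \(2^{k}\leq N\). By Theorems~\ref{thm:Obstruction} and~\ref{thm:Examples},
\[
2^{i+2}\leq(5i+\log_{2}d)\max_{2^{k}\leq N}c_{k},
\]
and this holds for only finitely many \(i\).
\end{proof}

The second bound in Theorem~\ref{thm:Obstruction} also gives a rate of growth.

\begin{corollary}
Any periodic orientation-reversing diffeomorphism of \(\Sigma_{i}\) with a fixed point has order at least \((n_{i}/d)^{1/5}/\log_{2}n_{i}\).
\end{corollary}
\begin{proof}
Passing to an odd power, we may assume that the order is \(2^{k}\). If \(2^{k}\geq n_{i}\), there is nothing to prove. Otherwise \(2^{i+2}\leq 2^{k}\log_{2}n_{i}\), and \(2^{i}>(n_{i}/d)^{1/5}\).
\end{proof}

\section{Towards reversals of arbitrary finite order}\label{sec:Towards}

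\subsection{The mapping class group}

None of the growth in Theorem~\ref{thm:Main} is visible up to isotopy. This is a consequence of standard facts.

\begin{proposition}\label{prop:MCG}
If \(g\) is an orientation-reversing diffeomorphism of a homotopy sphere \(\Sigma\) of dimension \(m\geq 6\), then \(g^{4}\) is isotopic to the identity.
\end{proposition}
\begin{proof}
Since \(\Sigma\) is a union of two discs, the disc theorem shows that every orientation-preserving diffeomorphism is isotopic to one supported in a fixed disc \(D^{m}\). It also shows that after an isotopy, \(g\) restricts to a reflection of \(D^{m}\). Under the Smale--Cerf isomorphism \(\pi_{0}\Diff_{\partial}(D^{m})\cong\Theta_{m+1}\) \cite{Cerf}, conjugation by a reflection changes the orientation of the twisted sphere. Conjugation by \([g]\) therefore inverts every orientation-preserving mapping class. It also fixes \([g]^{2}\), so \([g]^{4}=1\).
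\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Nielsen}]
Take \(\Sigma=\Sigma_{i}\) for \(i\) large, and take the subgroup generated by any orientation-reversing mapping class. A group of order at most \(N\) mapping onto it would contain an orientation-reversing diffeomorphism of order at most \(N\).
\end{proof}

\subsection{The remaining orders}

Theorem~\ref{thm:Obstruction} treats one order at a time. For a fixed sphere, its second bound exceeds the pole order once \(k\) is large, so it excludes only finitely many powers of \(2\). Theorem~\ref{thm:Main} thus leaves two possibilities. Either some homotopy sphere of order two has no periodic orientation-reversing diffeomorphism at all, or each has one and the least orders form an unbounded set. We do not know which of these holds.

\end{document}
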